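\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=purple,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Eis}{\mathrm{Eis}}
\newcommand{\CT}{\mathrm{CT}}
\newcommand{\eis}{\mathrm{eis}}
\newcommand{\ct}{\mathrm{ct}}
\newcommand{\ctl}{\mathrm{ct}^{\mathrm{loc}}}
\newcommand{\id}{\mathrm{id}}
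\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\DV}{\mathbb{D}_{\mathrm{Verd}}}
\newcommand{\DBZ}{\mathbb{D}_{\mathrm{BZ}}}

\begin{document}

\title{Finiteness of geometric Eisenstein series via a Koszul complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the finiteness and second adjointness theorems of Hamann, Hansen and Scholze for Eisenstein and constant term functors on the Fargues--Fontaine curve. A Koszul complex on the affine Grassmannian expresses these functors through Hecke operators and their values on very unstable bundles, where they are just extension by zero and restriction to a stratum. The argument uses neither Drinfeld's compactification nor the finiteness theorems for $p$-adic Hecke algebras, and it treats all reductive groups at once.
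\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Prologue}
Parabolic induction and the Jacquet functor have counterparts on the stack $\Bun_G$ of Fargues and Scholze \cite{FS}. Hamann, Hansen and Scholze \cite{HHS} showed that these counterparts have strong finiteness properties and satisfy Bernstein's second adjointness.

Their proof has two halves. The first is an induction over Levi subgroups and Harder--Narasimhan strata, starting from theorems of Dat, Helm, Kurinczuk and Moss on smooth representations \cite{DHKM}.\footnote{This half was found independently by Takaya \cite{Takaya}. We know of no proof of the second half other than the one in \cite{HHS}.} The second constructs Drinfeld's compactification of $\Bun_P$, shows that it is proper, and proves a local acyclicity theorem on it by means of Zastava spaces. In this paper we replace both halves by one exact sequence.

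\subsection{Main results}
Let $G$ be any connected reductive group over a nonarchimedean local field $E$ with residue field $\mathbb F_q$. Let $P=MU$ and $P^-=MU^-$ be opposite parabolics, and let $\Lambda$ be any $\mathbb Z_\ell[\sqrt q]$-algebra, where $\ell\nmid q$. Consider the maps
\[ \Bun_M\xleftarrow{\ \q\ }\Bun_P\xrightarrow{\ \p\ }\Bun_G. \]
With $\IC_{\Bun_P}$ the square root of the dualizing complex given by the modulus character \cite{HI}, put
\begin{align*}
\Eis_{P!}A&=\p_!(\q^*A\otimes\IC_{\Bun_P}), & \CT_{P!}B&=\q_!(\p^*B\otimes\IC_{\Bun_P}),\\
\Eis_{P*}A&=\p_*(\q^*A\otimes\IC_{\Bun_P}), & \CT_{P*}B&=\q_*(\p^!B\otimes\IC_{\Bun_P}^{-1}).
\end{align*}
We prove the following statement, which is \cite[Theorem 1.2.1]{HHS}.

\begin{theorem}[Theorems \ref{thm:compact} and \ref{thm:second}, \S\ref{sec:end}]\label{thm:main}\leavevmode
\begin{enumerate}
\item $\Eis_{P!}$ takes compact objects to compact objects. Both $\Eis_{P!}$ and $\Eis_{P*}$ take ULA objects supported on finitely many components of $\Bun_M$ to ULA objects.
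\item $\CT_{P*}$ takes ULA objects to ULA objects. For compact $B$, the restriction of $\CT_{P!}B$ to each component $\Bun_M^\alpha$ is compact.
\item Canonically, $\CT_{P!}\cong\CT_{P^-*}$.
\item On compact objects, $\DBZ\Eis_{P!}\cong\Eis_{P^-!}\DBZ$. On all objects, $\DV\Eis_{P!}\cong\Eis_{P*}\DV$ and $\DV\CT_{P!}\cong\CT_{P*}\DV$.
\end{enumerate}
\end{theorem}

The idea is already visible for $\mathrm{GL}_2$. Write $\Eis^{m,n}$ for the part of $\Eis_{P!}$ on which the subbundle has degree $m$ and the quotient has degree $n$. For $m>n$ this is extension by zero from a stratum, so its finiteness is obvious. Applying a minuscule Hecke operator to $\Eis^{m,n}$ gives, up to twists, an extension of $\Eis^{m+1,n}$ and $\Eis^{m,n+1}$. Hecke operators preserve compact and ULA objects, so finiteness follows by descending induction on $m-n$.

For general $G$ the analogous filtration has many steps and does not directly give a recursion. To get one, take a representation $V$ of $\widehat G$ of rank $r$ whose lowest weight is a character $\chi$ of $\widehat M$. The projection $V\to\chi$ has an exact Koszul complex
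\begin{equation}\label{eq:koszul}
0\to\wedge^rV\to\chi\otimes\wedge^{r-1}V\to\cdots\to\chi^{r-1}\otimes V\to\chi^r\to0.
\end{equation}
Its terms involve only representations of $\widehat G$, which act by Hecke operators, and powers of $\chi$, which act by translations of $\Bun_M$. We realize this complex on the affine Grassmannian and obtain the following result for the unnormalized functors $\eis_P=\p_!\q^*$ and $\ct_P=\q_!\p^*$.

\begin{theorem}[Corollary \ref{cor:resolution}]
After base change to a geometric point, there is an automorphism $\tau$ of $\Bun_M$, raising the slopes of $\Lie U$ by as much as we please, such that $\ct_P$ is a finite iterated extension of shifts of the functors
\[ \tau^{k*}\circ\ct_P\circ T_{\wedge^{r-k}V},\qquad 1\le k\le r. \]
The transposed statement holds for $\eis_P$.
\end{theorem}

Where the slopes of $\Lie U$ are positive, $\ct_P$ is restriction to a stratum and $\eis_P$ is extension by zero. Both compactness statements of Theorem \ref{thm:main} follow at once, and the statements on ULA objects are formal consequences. For second adjointness, the same complex shows that the comparison map has a one-sided inverse. Bernstein--Zelevinsky duality then supplies the inverse on the other side.

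\subsection{Sources and scope}
Filtering a Hecke operator by semi-infinite orbits goes back to Braverman and Gaitsgory \cite{BG}. For Eisenstein series on the Fargues--Fontaine curve it is due to Hamann \cite{Hamann}. Fargues and Scholze move to very unstable strata by a central cocharacter of $M$ in \cite[\S IX.7]{FS}. The map $a$ of \S\ref{sec:plucker} is an instance of a Drinfeld--Pl\"ucker structure \cite{Gaitsgory,FH}. Arkhipov and Bezrukavnikov \cite{AB} use Koszul complexes of this kind, made of central and Wakimoto sheaves, on the affine flag variety. The unit map in \S\ref{sec:second} and its relation to Bernstein--Zelevinsky duality are those of \cite[\S3.2]{HHS} and \cite{Takaya}, which follow \cite{DG}. What we add is the use of the Koszul complex to reduce the whole theorem to the unstable case.

No result of \cite{HHS}, \cite{Takaya} or \cite{DHKM} is used. In particular, restricting Theorem \ref{thm:main}(3) to the trivial $M$-bundle reproves the classical second adjointness of \cite{DHKM} for $\mathbb Z_\ell[\sqrt q]$-algebras. We do not reprove the theorems of \cite{HHS} on Drinfeld's compactification itself, which have other uses.

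\subsection*{Notation}
We put $\ast=\Spd\overline{\mathbb F}_q$ and let $C$ be a completed algebraic closure of $E$. We abbreviate $D(-,\Lambda)$ to $D(-)$ and $\DBZ$ to $\bD$, and we trivialize Tate twists. Smooth means cohomologically smooth. Slopes are always slopes of vector bundles. We assume $P\neq G$, the other case being trivial.

For $S$ over $\Spd C$, the curve $X_S$ has a distinguished degree one divisor $x$, with local equation $\xi$. Loop groups and the Grassmannian $\Gr_G=LG/L^+G$ are formed at $x$. Complexes on a Grassmannian are always assumed to be supported on finitely many Schubert cells.

An \emph{affine fibration} is a map $u$ which is v-locally a finite composite of $\mathbb A^1$-torsors. Such a map is smooth, $u^!$ is a shift of $u^*$, and the trace $u_!u^!\to\id$ is an isomorphism.

\section{Recollections}

This section lists the results that we take from the literature.

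\subsection{Sheaves on $\Bun_G$}
For $b\in B(G)$ let $i_b:\Bun_G^b\to\Bun_G$ be the stratum of the bundle $\cE_b$. The automorphism group scheme $\cG_b$ of $\cE_b$ over $X_S$ has a Lie algebra graded by slopes. Let $\cG_b^{\ge0}$, $\cG_b^{\le0}$ and $\cG_b^0$ be the corresponding opposite parabolics and their common Levi.

\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} $D(\Bun_G)$ is compactly generated. An object $A$ is compact if and only if $i_b^*A$ is compact for all $b$ and zero for almost all $b$. It is ULA if and only if $R\Hom(B,A)$ is perfect for every compact $B$ \cite[Theorems V.4.1, V.7.1]{FS}.

\item\label{B2} Put $\langle A,B\rangle=R\Gamma_c(\Bun_G,A\otimes B)$. For compact $A$ there is a compact $\bD A$ with $R\Hom(\bD A,B)=\langle A,B\rangle$. The symmetry of the pairing induces $\bD^2\cong\id$. If $A$ is extended by zero from an open substack, then so is $\bD A$ \cite[Theorem V.5.1]{FS}, \cite[Proposition 1.1]{HI}.

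\item\label{B3} $\Bun_G^b$ is the classifying stack of the automorphism group of $\cE_b$, and every such automorphism is a section of $\cG_b^{\ge0}$. Pullback along $\Bun_G^b\to[\ast/G_b(E)]$ is an equivalence on sheaf categories \cite[\S III.5, Proposition V.2.2]{FS}.

\item\label{B4} Let $\cM_b$ be the stack of $\cG_b^{\le0}$-torsors whose induced $\cG_b^0$-torsor is trivial v-locally on $S$. The map $\pi_b:\cM_b\to\Bun_G$ is smooth. The map $q_b:\cM_b\to[\ast/G_b(E)]$ has a section $e_b$, given by the split torsors, whose image is $\pi_b^{-1}(\Bun_G^b)$. Over the base $\ast$ one has $q_{b*}\cong e_b^*$ \cite[\S V.3, Proposition V.4.2, Corollary V.4.3]{FS}.

\item\label{B5} The map $\q$ is smooth and $\q^!=\q^*\otimes\IC_{\Bun_P}^{\otimes2}$ \cite{HI}. By definition $\IC_{\Bun_P}=\q^*\Delta_P$ for an invertible object $\Delta_P\in D(\Bun_M)$, and $\Delta_{P^-}=\Delta_P^{-1}$.
\end{enumerate}

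Thus $\Eis_{P!}=\eis_P(-\otimes\Delta_P)$ and $\CT_{P!}=\Delta_P\otimes\ct_P$, and there are adjunctions $\Eis_{P!}\dashv\CT_{P*}$ and $\CT_{P!}\dashv\Eis_{P*}$. The projection formula gives
\begin{equation}\label{eq:transpose}
\langle\eis_PA,B\rangle=\langle A,\ct_PB\rangle,\qquad \langle\Eis_{P!}A,B\rangle=\langle A,\CT_{P!}B\rangle.
\end{equation}

\subsection{Geometric Satake}
Representations of dual groups are on finite projective modules. For a complex $Y$ on $L^+M\backslash\Gr_G$, define $\ctl(Y)\in D(L^+M\backslash\Gr_M)$ as follows: restrict to $\Gr_P$, take the $!$-pushforward to $\Gr_M$, and shift by $\langle2\rho_G-2\rho_M,\nu\rangle$ on the component $\nu$.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} There is a monoidal functor $W\mapsto\cS_W$ from representations of $\widehat G$ to $D(L^+G\backslash\Gr_G)$, equipped with convolution $\star$. It takes short exact sequences to exact triangles \cite[Theorem VI.11.1]{FS}. We write $\cS^M$ for the same functor for $M$.

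\item\label{S2} On a Schubert cell of dimension $n$, the stalks of $\cS_W$ lie in degrees $\le-n$. If $\mu$ is dominant and all weights of $W$ are $\le\mu$, then $\cS_W$ is supported on $\Gr_{\le\mu}$ and restricts to the constant complex $W_\mu[\langle2\rho_G,\mu\rangle]$ on $\Gr_\mu$. The weight space $W_\nu$ is the compactly supported cohomology of $\cS_W$ on the semi-infinite orbit through $\nu(\xi)$ \cite[\S\S VI.7, VI.11]{FS}.

\item\label{S3} Restriction to the complement of the diagonal is fully faithful on the Satake category over $(\Div^1)^2$. The fusion product $\cS_W\circledast\cS_{W'}$ is the pushforward of the twisted exterior product from the convolution Grassmannian. It equals the exterior product off the diagonal and $\cS_W\star\cS_{W'}$ on it. The functor $\ctl$ preserves Satake categories and commutes with fusion. With the resulting monoidal structure, $\ctl(\cS_W)=\cS^M_{W|\widehat M}$ \cite[Propositions VI.9.3, VI.9.4, VI.9.6, \S VI.11]{FS}.
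\end{enumerate}

We also use that the semi-infinite orbit through the antidominant point $(w_0\mu)(\xi)$ meets $\Gr_{\le\mu}$ only in that point (compare \cite[Theorem 3.2]{MV}). Indeed, $\mathbb G_m$ contracts the orbit to the point \cite[\S VI.3]{FS}, while the big cell of $\Gr_\mu$ is a $\mathbb G_m$-stable open neighbourhood of the point that lies in the opposite orbit.

\subsection{Coefficients and change of base}\label{sec:coeff}
If a power of $\ell$ kills $\Lambda$, then $D(-)$ is the \'etale formalism of \cite{FS}. For general $\Lambda$ we adopt the convention of \cite{HHS}. Thus $D(-)$ is the motivic formalism, base changed along the realization $D_{\mathrm{mot}}(\ast)\to D(\Lambda)$, and we use the motivic versions of the results of \cite{FS} from \cite{Motivic}. The representations that occur below are built from one Weyl module with Galois invariant highest weight, so their Satake sheaves exist over $\Div^1$, and motivically.

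For torsion $\Lambda$, pullback is an equivalence
\begin{equation}\label{eq:base}
D(\Bun_G)\cong D(\Bun_G\times\Spd C)
\end{equation}
by \cite[Corollary V.2.3]{FS}. For general $\Lambda$, on stacks over $\Spd C$, we base change the motivic formalism along
\[ D_{\mathrm{mot}}(\Spd C)\to D_{\mathrm{mot}}(\ast)\to D(\Lambda), \]
where the first arrow is the symmetric monoidal nearby cycles functor of \cite{Berkovich}. Then \eqref{eq:base} again holds, by the K\"unneth formula for $\Bun_G$ in \cite{Motivic}.

In both cases the change of base commutes with $\otimes$, $*$-pullback and $!$-pushforward. It is therefore compatible with $\eis_P$, with $\ct_P$, and with the unit map of \S\ref{sec:second}. We may thus prove statements about these over either base, and we suppress the base from the notation. Whenever loop groups appear it is $\Spd C$.

\section{A Koszul complex on the affine Grassmannian}\label{sec:koszul}

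In this section we lift \eqref{eq:koszul} to $\Gr_G$. Let $\lambda$ be a positive integer multiple of the sum of the coroots attached to the roots in $U$. This is a central cocharacter of $M$, defined over $E$, with strictly positive weights on $\Lie U$. Put $t=\lambda(\xi)$, and let $d$ be the even integer $\langle2\rho_G,\lambda\rangle$.

\subsection{The Pl\"ucker map}\label{sec:plucker}
For $k\in\mathbb Z$ let $K_k=t^{-k}L^+Gt^k$ be the stabilizer of $t^{-k}\in\Gr_G$. The groups $K_k\cap LU$ increase with $k$, and the groups $K_k\cap LU^-$ decrease. For an interval of integers $I=[m,n]$ put $K_I=K_m\cap K_n$. If $m<n$, then
\begin{equation}\label{eq:iwahori}
K_I=(K_n\cap LU^-)(K_m\cap LP)=(K_m\cap LU)(K_n\cap LP^-).
\end{equation}
To see this, assume $m=0$. An element $g\in K_I$ reduces modulo $\xi$ into $P$, so $g=u^-p$ with $u^-\in L^+U^-$ and $p\in L^+P$. Since $L^+P\subset K_n$, also $u^-\in K_n$. The second equality is symmetric. In particular $K_I\subset K_k$ for all $k\in I$.

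For a representation $W$ of $\widehat G$ put
\[ \cS_W\langle k\rangle=t^{-k}\cdot\cS_W[kd]\in D(K_k\backslash\Gr_G). \]
Thus $\cS_1\langle k\rangle$ is a shifted skyscraper at $t^{-k}$, and $\cS_W\langle k\rangle=\cS_1\langle k\rangle\star\cS_W$. Let $\chi$ be the character $-\lambda$ of $\widehat M$, so that $\cS^M_\chi$ is the skyscraper at $t^{-1}$. Translation by $t$ acts compatibly on $\Gr_G$, $\Gr_P$ and $\Gr_M$, so \ref{S3} gives
\[ \ctl(\cS_W\langle k\rangle)=\cS^M_{\chi^k\otimes W}. \]

Let $V$ be the Weyl module with lowest weight $-\lambda$, and let $r$ be its rank. By \ref{S2}, the stalk of $\cS_V$ at $t^{-1}$ is $\Lambda[d]$. Restriction to this point is a $K_{[0,1]}$-equivariant map
\[ a:\cS_V\to\cS_1\langle1\rangle. \]
Convolving with $\cS_W$ and translating, we get $K_{[k,k+1]}$-equivariant maps, natural in $W$,
\[ a_W:\cS_{V\otimes W}\langle k\rangle\to\cS_W\langle k+1\rangle. \]

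\begin{lemma}\label{lem:plucker}\leavevmode
\begin{enumerate}
\item There is a surjection $\varepsilon:V\to\chi$ of $\widehat M$-representations such that $\ctl(a_W)$ is induced by $\varepsilon\otimes\id_W$.
\item The following composite is zero:
\[ \cS_{\wedge^2V\otimes W}\langle k\rangle\to\cS_{V\otimes V\otimes W}\langle k\rangle\xrightarrow{a_W\circ a_{V\otimes W}}\cS_W\langle k+2\rangle. \]
\item If $j\le k$ lie in $I$ and $e<0$, then $\Hom(\cS_W\langle j\rangle,\cS_{W'}\langle k\rangle[e])=0$ in $D(K_I\backslash\Gr_G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By translation we may take $k=0$. The map $\ctl(a)$ lies in the Satake category of $M$, so it comes from a map $\varepsilon:V\to\chi$. The semi-infinite orbit through $t^{-1}$ meets the support of $\cS_V$ only in $t^{-1}$. Hence $\varepsilon$ is bijective on the weight space of weight $-\lambda$, and so it is surjective.

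For general $W$ we separate the two legs. On the convolution Grassmannian over $(\Div^1)^2$, restrict the twisted exterior product of $\cS_V$ and $\cS_W$ to the closed subspace where the first modification is $t^{-1}$. Pushing forward gives an $L^+M$-equivariant map
\[ \cS_V\circledast\cS_W\to t_1^{-1}\cdot(\cS_1\circledast\cS_W)[d], \]
where $t_1$ denotes translation by $\lambda$ at the first leg. This map is $a_W$ on the diagonal and $a\boxtimes\id$ off the diagonal. Its constant term is a map $\cS^M_V\circledast\cS^M_W\to\cS^M_\chi\circledast\cS^M_W$ which agrees with $\varepsilon\circledast\id$ off the diagonal. By \ref{S3} the two agree everywhere. Now restrict to the diagonal.

(2) The composite is obtained from the case $W=1$, $k=0$ by convolution and translation. In that case the target is a skyscraper at $t^{-2}$. The weight $-2\lambda$ is extremal in $V\otimes V$ and does not occur in $\wedge^2V$. By \ref{S2}, the stalk of $\cS_{\wedge^2V}$ at $t^{-2}$ is zero.

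(3) Convolution with $\cS_{W'}$ has left adjoint given by convolution with $\cS_{W'^\vee}$. So the group in question is $\Hom(N,\Lambda[(k-j)d+e])$, computed $K_I$-equivariantly on a point, where $N$ is the stalk of $\cS_{W\otimes W'^\vee}$ at $t^{j-k}$. This point lies in a Schubert cell of dimension $(k-j)d$, so $N$ lies in degrees $\le-(k-j)d$. The target lies in a strictly larger degree. The powers of $K_I$ have no cohomology in negative degrees, so by descent there are no nonzero maps.
\end{proof}

\subsection{Construction of the complex}
For $0\le k\le r$ put
\[ Y^k=\cS_{\wedge^{r-k}V}\langle k\rangle\in D(K_{[0,r]}\backslash\Gr_G). \]
The weights of $V$ lie in the root lattice of $\widehat G$, so $\wedge^rV$ is trivial. Hence $Y^0$ and $Y^r$ are shifted skyscrapers at $1$ and $t^{-r}$.

\begin{theorem}\label{thm:koszul}
There are exact triangles $Q_{k-1}\to Y^k\to Q_k$ in $D(K_{[0,r]}\backslash\Gr_G)$, for $1\le k\le r$, such that $Q_0=Y^0$ and $\ctl(Q_r)=0$.
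\end{theorem}

We need a standard lemma, for which compare \cite[\S1]{Orlov}. Given a complex $Y^0\to\cdots\to Y^r$ in a triangulated category, call a sequence of exact triangles $Q_{k-1}\to Y^k\to Q_k$ with $Q_0=Y^0$ a \emph{tower} if the composites $Y^k\to Q_k\to Y^{k+1}$ are the differentials.

\begin{lemma}\label{lem:tower}
If $\Hom(Y^j,Y^k[e])=0$ for $j<k$ and $e<0$, then a tower exists, and $Q_r$ is unique up to isomorphism.
\end{lemma}

\begin{proof}
Suppose the tower is built up to $Q_k$, and put $Q_{-1}=0$. Each $Q_j$ is an extension of the objects $Y^i[j-i]$ with $i\le j$, so $\Hom(Q_j[1],Y^{k+1})=0$ for $j\le k$. The case $j=k-2$ shows that a map $Q_{k-1}\to Y^{k+1}$ is determined by its restriction to $Y^{k-1}$. Hence $Q_{k-1}\to Y^k\to Y^{k+1}$ is zero, and the differential extends to a map $Q_k\to Y^{k+1}$. The case $j=k-1$ shows that the extension is unique. Its cone is $Q_{k+1}$.
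\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:koszul}]
Define $Y^k\to Y^{k+1}$ as the comultiplication $\wedge^{r-k}V\to V\otimes\wedge^{r-k-1}V$ followed by $a_{\wedge^{r-k-1}V}$. The twofold comultiplication factors through $\wedge^2V\otimes\wedge^{r-k-2}V$. So Lemma \ref{lem:plucker}(2) and the naturality of $a_W$ show that this is a complex. By Lemmas \ref{lem:plucker}(3) and \ref{lem:tower}, it has a tower $(Q_k)$.

By Lemma \ref{lem:plucker}(1), the complex $\ctl(Y^\bullet)$ is the image under $\cS^M$ of the Koszul complex \eqref{eq:koszul} of $\varepsilon$, which is split exact as a complex of modules. One tower for it is $(\ctl(Q_k))$. By \ref{S1}, another is given by the cokernels of the differentials in \eqref{eq:koszul}, and this one ends in $0$. The proof of Lemma \ref{lem:plucker}(3), applied to $M$ with $j=k=0$, shows that the hypothesis of Lemma \ref{lem:tower} holds for $\ctl(Y^\bullet)$. Hence $\ctl(Q_r)=0$.
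\end{proof}

\section{The geometry of $\Bun_P$}

We first treat the unstable range, and then let the Koszul complex act on $\Bun_G$.

\subsection{Unstable bundles}

\begin{definition}
An $M$-bundle is \emph{$P$-positive} if the vector bundle associated with $\Lie U$ has only strictly positive slopes.
\end{definition}

This is an open condition, by semicontinuity of the Harder--Narasimhan polygon. We use the same letter for $b\in B(M)$ and its image in $B(G)$, and a superscript to indicate the group when necessary. The next lemma is well known; compare \cite{HI} and \cite[\S2.1]{Takaya}.

\begin{lemma}\label{lem:unstable}
Let $b\in B(M)$ be $P$-positive.
\begin{enumerate}
\item The map $\p$ identifies $\q^{-1}(\Bun_M^b)$ with $\Bun_G^b$. For the resulting map $\q_b:\Bun_G^b\to\Bun_M^b$, both $\q_b^*$ and $\q_{b!}$ are equivalences, and
\[ \eis_P\circ i_{b!}=i_{b!}\circ\q_b^*,\qquad i_b^*\circ\ct_P=\q_{b!}\circ i_b^*. \]
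\item There is an isomorphism $\Bun_{P^-}\times_{\Bun_M}\cM_b^M\cong\cM_b^G$ over $\Bun_G\times[\ast/G_b(E)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Twist all groups by the $M$-bundle $\cE_b$. Then $\Lie U$ has positive slopes and $\Lie U^-$ has negative slopes. Hence $G_b=M_b$, the group $\cG_b^{\ge0}$ lies in the twist of $P$, and $\cG_b^{\le0}$ is the preimage in the twist of $P^-$ of the corresponding parabolic for $M$. The last fact gives (2).

The twist of $U$ is an iterated extension of vector bundles with positive slopes, whose $H^1$ vanishes locally on $S$ \cite[Proposition II.3.4]{FS}. So every $P$-bundle over $\Bun_M^b$ is v-locally isomorphic to $\cE_b\times^MP$. By \ref{B3} this $P$-bundle has the same automorphisms as the induced $G$-bundle, which gives the identification in (1). The functor $\q_b^*$ is an equivalence by \ref{B3}. As $\q_b$ is smooth, $\q_{b!}$ is an invertible twist of its left adjoint. The two formulas follow by base change.
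\end{proof}

\begin{lemma}\label{lem:bounded}
For $b\in B(G)$ and $\alpha\in\pi_0(\Bun_M)$, the image of $\p^{-1}(\Bun_G^b)$ in $\Bun_M$ meets only finitely many strata of $\Bun_M^\alpha$.
\end{lemma}

\begin{proof}
Let $\cF$ be a $P$-reduction of $\cE_b$ lying over $\Bun_M^\alpha$, at a geometric point. Its adjoint bundle is a subbundle of that of $\cE_b$, so its slopes are bounded above in terms of $b$. Its degree is determined by $\alpha$, so its slopes are also bounded below. The same lower bound holds for its quotient, the adjoint bundle of $\cF\times^PM$. This bounds the pairings of the Newton point of $\cF\times^PM$ with all roots of $M$. Since the Kottwitz invariant is fixed, only finitely many elements of $B(M)$ can occur.
\end{proof}

\subsection{Level structures}
Fix $\lambda$ as in \S\ref{sec:koszul}, and write $P^+=P$. For $H=G$, $P^\pm$ or $M$, let $\Bun_H^\infty\to\Bun_H$ be the $L^+H$-torsor of trivializations on the formal disc at $x$. By Beauville--Laszlo gluing, the right action of $L^+H$ extends to $LH$, functorially in $H$. For an interval $I$ put
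\[ \cB_I=\Bun_G^\infty/K_I,\qquad \cB_I^\pm=\Bun_{P^\pm}^\infty/(K_I\cap LP^\pm). \]
These come with maps $\Bun_M\xleftarrow{\q_I^\pm}\cB_I^\pm\xrightarrow{\p_I^\pm}\cB_I$, and with sections $\Bun_M\to\cB_I^\pm$. We set
\[ \eis_I^\pm=\p_{I!}^\pm\,\q_I^{\pm*},\qquad \ct_I=\q_{I!}^+\,\p_I^{+*}. \]
For $I=[0,0]$ we recover $\eis_{P^\pm}$ and $\ct_P$.

The element $t^{-1}$ is central in $LM$, so it induces an automorphism $\tau$ of $\Bun_M$. This permutes the strata. It twists the part of $\Lie U$ of $\lambda$-weight $w$ by $\mathcal O(wx)$, and so raises its slopes by $w$. Hence, for a given quasicompact open $\Omega\subset\Bun_M$, we can choose $\lambda$ so large that
\begin{equation}\label{eq:large}
\tau^k(\Omega)\text{ is $P$-positive and }\tau^{-k}(\Omega)\text{ is $P^-$-positive for all }k\ge1.
\end{equation}

The action of $t^{-k}$ identifies the diagram for $[k,k]$ with the diagram for $[0,0]$, and acts by $\tau^k$ on $\Bun_M$. For $k\in I$ we write $f_k:\cB_I\to\cB_{[k,k]}\cong\Bun_G$ for the projection.

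\begin{lemma}\label{lem:level}
Let $J\subset I$ be intervals with the same left endpoint.
\begin{enumerate}
\item The map $f:\cB_I\to\cB_J$ is smooth, and $f^!$ is a shift of $f^*$.
\item We have $\cB_I^+=\cB_J^+$, and $\cB_I^-\to\cB_J^-$ is an affine fibration.
\item The map $\cB_I^-\to\cB_J^-\times_{\cB_J}\cB_I$ is an open immersion.
\end{enumerate}
If instead $J$ and $I$ have the same right endpoint, the same holds with the signs exchanged.
\end{lemma}

\begin{proof}
Write $I=[m,n]$ and $J=[m,n']$ with $n'<n$. Both $K_I$ and $K_J$ meet $LP$ in $K_m\cap LP$. The maps $\cB_I^-\to\cB_J^-$ and $f$ are the bundles associated with the two sides of the inclusion
\[ (K_{n'}\cap LU^-)/(K_n\cap LU^-)\subset K_J/K_I. \]
The left side is an affine fibration over the base. If $n'>m$, the inclusion is an equality by \eqref{eq:iwahori}. If $n'=m$, the right side is a Schubert cell, which is an affine fibration over $G/P$ \cite[Proposition VI.2.4]{FS}. By \eqref{eq:iwahori}, the left side is then the preimage of the big cell of $G/P$. In both cases the dualizing complex of $K_J/K_I$ is equivariantly a shift of $\Lambda$, because $K_I$ is connected. The last assertion is symmetric.
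\end{proof}

\subsection{The resolution}
Consider the Hecke correspondence
\[ \cB_I\xleftarrow{\ h_1\ }\Bun_G^\infty\times^{K_I}\Gr_G\xrightarrow{\ h_2\ }\Bun_G,\qquad h_2(y,g)=yg. \]
An object $Y\in D(K_I\backslash\Gr_G)$ defines two functors, both exact in $Y$:
\[ T_Y=h_{1!}(Y\otimes h_2^*-),\qquad T'_Y=h_{2!}(Y\otimes h_1^*-). \]
For $I=[0,0]$ and $Y=\cS_W$ these are the Hecke operator $T_W$ and its transpose $T'_W$. By \ref{S1} they have the colimit preserving right adjoints $T_{W^\vee}$ and $T'_{W^\vee}$, so they preserve compact objects (compare \cite[Theorem IX.2.2]{FS}).

From now on let $I=[0,r]$, so that $\cB_I^+=\Bun_P$. For $Y=\cS_W\langle k\rangle$ with $k\in I$, the functors $T_Y$ and $T'_Y$ are shifts of $f_k^*T_W$ and $T'_Wf_{k!}$. The map $\cB_I^+=\cB_{[0,k]}^+\to\cB_{[k,k]}^+$ is an affine fibration by Lemma \ref{lem:level}. Hence, up to shift,
\begin{equation}\label{eq:terms}
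\ct_I\circ T_Y\cong\tau^{k*}\circ\ct_P\circ T_W,\qquad T'_Y\circ\eis_I^+\cong T'_W\circ\eis_P\circ\tau^k_*.
\end{equation}

\begin{proposition}\label{prop:vanishing}
If $Y\in D(K_I\backslash\Gr_G)$ satisfies $\ctl(Y)=0$, then $\ct_I\circ T_Y=0$ and $T'_Y\circ\eis_I^+=0$.
\end{proposition}

\begin{proof}
Both functors are given by the kernel $Y$ on the correspondence
\[ \Bun_M\leftarrow\Bun_P^\infty\times^{L^+P}\Gr_G\to\Bun_G. \]
The support of $Y$ is stratified by its intersections with finitely many components of $\Gr_P$ \cite[Proposition VI.3.1]{FS}. By excision we may therefore replace $\Gr_G$ by $\Gr_P$. The middle term then classifies modifications $\cF\dashrightarrow\cF'$ of $P$-bundles at $x$. Both outer maps factor through the map $\rho$ which remembers $\cF'$ and the induced modification of $M$-bundles. It suffices to show that $\rho_!Y=0$, and this can be checked at geometric points.

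At such a point, choose trivializations in which the modification of $M$-bundles is $g=\mu(\xi)$, for a cocharacter $\mu$ of $M$. Put $U_1=L^+U$ and $U_2=gL^+Ug^{-1}$, and regard $Y$ as a complex on $U_1\backslash LU/U_2$ by means of $u\mapsto ug$. The fibre of $\rho$ is $U_1\backslash LU$. The fibre of $\Gr_P\to\Gr_M$ at $g$ is $LU/U_2$, and by hypothesis $R\Gamma_c(LU/U_2,Y)=0$.

It remains to compare the two quotients. For large $n$, the group $U_3=t^{-n}L^+Ut^n$ contains $U_1$, $U_2$ and the support of $Y$. Choose a normal congruence subgroup $U_0\subset U_3$ contained in $U_1\cap U_2$, and put $\overline U_i=U_i/U_0$. By \cite[Lemma VI.4.1]{FS}, $Y$ descends to $\overline U_1\backslash\overline U_3/\overline U_2$. Now $\overline U_3$ is an affine fibration over both $\overline U_1\backslash\overline U_3$ and $\overline U_3/\overline U_2$. So $R\Gamma_c(U_1\backslash LU,Y)$ and $R\Gamma_c(LU/U_2,Y)$ are both shifts of $R\Gamma_c(\overline U_3,Y)$, and all three vanish.
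\end{proof}

\begin{corollary}\label{cor:resolution}
The functors $\ct_P$ and $\eis_P$ are finite iterated extensions of shifts of the functors
\[ \tau^{k*}\circ\ct_P\circ T_{\wedge^{r-k}V}\qquad\text{and}\qquad T'_{\wedge^{r-k}V}\circ\eis_P\circ\tau^k_*, \]
respectively, with $1\le k\le r$.
\end{corollary}

\begin{proof}
Apply $Y\mapsto\ct_IT_Y$ and $Y\mapsto T'_Y\eis_I^+$ to the triangles of Theorem \ref{thm:koszul}. They kill $Q_r$ by Proposition \ref{prop:vanishing}. Their values on the $Y^k$, including $Q_0=Y^0$, are given by \eqref{eq:terms}.
\end{proof}

\section{Finiteness theorems}

\subsection{Preservation of compact objects}

\begin{theorem}\label{thm:compact}
The functor $\eis_P$ preserves compact objects. For each $\alpha\in\pi_0(\Bun_M)$, so does $B\mapsto(\ct_PB)|_{\Bun_M^\alpha}$.
\end{theorem}

\begin{proof}
For $b\in B(M)$, consider the functors $\eis_P\circ i_{b!}$ and $i_b^*\circ\ct_P$. If $b$ is $P$-positive, they preserve compact objects by Lemma \ref{lem:unstable}(1) and \ref{B1}. For arbitrary $b$, choose $\lambda$ so that $\tau^k(b)$ is $P$-positive for all $k\ge1$, as in \eqref{eq:large}. Hecke operators and their transposes preserve compact objects, so Corollary \ref{cor:resolution} shows that the two functors for $b$ do as well.

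A compact object of $D(\Bun_M)$ is a finite extension of objects $i_{b!}\sigma$ with $\sigma$ compact. This gives the first claim. If $B$ is compact, then all stalks of $\ct_PB$ are compact, and by Lemma \ref{lem:bounded} only finitely many of those on $\Bun_M^\alpha$ are nonzero. Now apply \ref{B1}.
\end{proof}

\subsection{Second adjointness}\label{sec:second}
The natural map
\begin{equation}\label{eq:open}
\Bun_M\to\Bun_P\times_{\Bun_G}\Bun_{P^-}
\end{equation}
identifies its source with the locus where the two reductions are everywhere transverse. It is an open immersion, because $G/M$ is open in $G/P\times G/P^-$ and $|X_S|\to|S|$ is closed. By base change, $\ct_P\eis_{P^-}$ is pull-push through the target of \eqref{eq:open}. Extension by zero therefore defines $\eta_P:\id\to\ct_P\eis_{P^-}$, and hence maps
\[ s_P(A,B):R\Hom(\eis_{P^-}A,B)\to R\Hom(A,\ct_PB). \]

\begin{theorem}\label{thm:second}
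The maps $s_P(A,B)$ are isomorphisms. Thus $\eis_{P^-}$ is left adjoint to $\ct_P$.
\end{theorem}

The proof uses three lemmas. The first treats the unstable range.

\begin{lemma}\label{lem:secondunstable}
If $A$ is extended by zero from the $P$-positive locus, then $s_P(A,B)$ is an isomorphism.
\end{lemma}

\begin{proof}
We work over $\ast$. Say that an object $N$ on $\Bun_G$ or $\Bun_M$ is \emph{attached to $b$} if $R\Hom(N,B)\to R\Hom(i_b^*N,i_b^*B)$ is an isomorphism for all $B$. Considering the cone of $B\to i_{b*}i_b^*B$, this is equivalent to asking that $R\Hom(N,B)=0$ whenever $i_b^*B=0$. For an invertible $\cL$ on $\cM_b$ and any $\sigma\in D([\ast/G_b(E)])$, \ref{B4} gives
\[ R\Hom(\pi_{b!}(\cL\otimes q_b^*\sigma),B)=R\Hom(\sigma,e_b^*(\cL^{-1}\otimes\pi_b^!B)). \]
So $\pi_{b!}(\cL\otimes q_b^*\sigma)$ is attached to $b$. For $\cL=\pi_b^!\Lambda$ the right side is $R\Hom(\sigma,i_b^*B)$. Hence these objects, for $b$ in a given open substack, generate the sheaves on that substack under colimits.

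We may therefore assume $A=\pi^M_{b!}(\cL\otimes q_b^*\sigma)$ with $b$ a $P$-positive element. By Lemma \ref{lem:unstable}(2), the object $N=\eis_{P^-}A$ has the same form for $G$. Thus $A$ and $N$ are both attached to $b$, and $s_P(A,B)$ becomes the composite
\[ R\Hom(i_b^*N,i_b^*B)\to R\Hom(i_b^*\ct_PN,i_b^*\ct_PB)\to R\Hom(i_b^*A,i_b^*\ct_PB). \]
The first map is induced by the equivalence $\q_{b!}$ of Lemma \ref{lem:unstable}(1). The second is induced by $i_b^*\eta_P:i_b^*A\to i_b^*\ct_PN$. Here the target is a pushforward from $\Bun_G^b\times_{\Bun_G}\cM_b^G$, and the map is extension by zero from the preimage of \eqref{eq:open}. By \ref{B4} this fibre product consists of split torsors, for which the two reductions are transverse. So the preimage is everything, and $i_b^*\eta_P$ is an isomorphism.
\end{proof}

The second lemma expresses the symmetry between $P$ and $P^-$. It makes sense by Theorem \ref{thm:compact}.

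\begin{lemma}\label{lem:symmetry}
For compact $A$ there is a map $\theta_P(A):\bD\,\eis_P\bD A\to\eis_{P^-}A$ such that $s_P(A,B)$ is identified with precomposition by $\theta_P(A)$, naturally in $B$. Moreover $\bD\theta_P(A)=\theta_{P^-}(\bD A)$.
\end{lemma}

\begin{proof}
Put $A'=\bD A$. By \ref{B2} and \eqref{eq:transpose},
\[ R\Hom(A,\ct_PB)=\langle A',\ct_PB\rangle=\langle\eis_PA',B\rangle=R\Hom(\bD\,\eis_PA',B). \]
Yoneda's lemma gives $\theta_P(A)$. It corresponds to the image of the class $\id_A\in H^0\langle A',A\rangle$ under the map
\[ \langle A',A\rangle\to R\Gamma_c(\Bun_P\times_{\Bun_G}\Bun_{P^-},A'\boxtimes A)=\langle\eis_PA',\eis_{P^-}A\rangle \]
given by extension by zero along \eqref{eq:open}. This description is unchanged when $(P,A)$ and $(P^-,A')$ are interchanged. By \ref{B2}, interchanging the two arguments of the pairing corresponds to applying $\bD$.
\end{proof}

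The third lemma says that $s_P$ does not depend on the level. By Lemma \ref{lem:level}, for any interval $I=[m,n]$ the stack $\cB_I^+\times_{\cB_I}\cB_I^-$ is open in the corresponding stack for $[m,m]$. It therefore contains $\Bun_M$ as an open substack. As above we obtain $\eta_I:\id\to\ct_I\eis_I^-$ and maps $s_I(A,B)$, now with $B\in D(\cB_I)$.

\begin{lemma}\label{lem:secondlevel}
For $k\in I$ and $B\in D(\Bun_G)$, the map $s_I(A,f_k^*B)$ is isomorphic to a shift of $s_P(\tau^k_*A,B)$.
\end{lemma}

\begin{proof}
For $I=[k,k]$ this is transport of structure by $t^{-k}$. In general we pass from $[m,n]$ to $[m,k]$ and then to $[k,k]$. So let $J\subset I$ share an endpoint, and let $f:\cB_I\to\cB_J$ be the projection. It suffices to identify $s_I(A,f^*B)$ with a shift of $s_J(A,B)$, for $B\in D(\cB_J)$. We use Lemma \ref{lem:level} throughout.

Suppose the left endpoints agree. Then $\ct_If^*=\ct_J$. The open immersion $\cB_I^-\to\cB_J^-\times_{\cB_J}\cB_I$ gives a map $\varphi:\eis_I^-\to f^*\eis_J^-$. We have $\ct_I(\varphi)\circ\eta_I=\eta_J$, since extension by zero is compatible with composition of open immersions. Thus $s_J(A,B)$ is the composite of $s_I(A,f^*B)$ with
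\[ R\Hom(\eis_J^-A,B)\to R\Hom(\eis_I^-A,f^*B),\qquad \beta\mapsto f^*\beta\circ\varphi. \]
This last map is an isomorphism. Indeed, the adjoint $f_!(f^!\Lambda\otimes\eis_I^-A)\to\eis_J^-A$ of $\varphi$ is obtained by applying $\p^-_{J!}$ to the trace $u_!u^!\q_J^{-*}A\to\q_J^{-*}A$ of the affine fibration $u:\cB_I^-\to\cB_J^-$.

Suppose the right endpoints agree. Then $f_!\eis_I^-=\eis_J^-$, so $s_I(A,f^!B)$ and $s_J(A,B)$ have the same source. The open immersion $\cB_I^+\to\cB_J^+\times_{\cB_J}\cB_I$ gives a map $\psi:\ct_I\to\ct_Jf_!$ with $\psi\circ\eta_I=\eta_J$. By naturality of $\psi$, the map $s_J(A,B)$ is $s_I(A,f^!B)$ followed by composition with
\[ \ct_If^!B\xrightarrow{\ \psi\ }\ct_Jf_!f^!B\to\ct_JB. \]
This composite is obtained by applying $\q^+_{J!}$ to the trace $u_!u^!\p_J^{+*}B\to\p_J^{+*}B$ of the affine fibration $u:\cB_I^+\to\cB_J^+$, so it is an isomorphism. Finally, $f^!B$ is a shift of $f^*B$.
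\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:second}]
We may assume that $A$ is compact. Suppose first that $A$ is extended by zero from the $P^-$-positive locus. Then so is $\bD A$, by \ref{B2}. Lemma \ref{lem:secondunstable} for $P^-$ shows that $\theta_{P^-}(\bD A)$ is an isomorphism. By Lemma \ref{lem:symmetry}, $\theta_P(A)$ is one too, and the theorem holds for $A$.

In general $A$ is extended by zero from a quasicompact open $\Omega$. Choose $\lambda$ as in \eqref{eq:large}, and put $I=[0,r]$ and $A_1=\tau^{-r}_*A$. By Lemma \ref{lem:secondlevel}, the map $s_I(A_1,T_{Y^k}B)$ is a shift of
\[ s_P(\tau^{k-r}_*A,\,T_{\wedge^{r-k}V}B). \]
For $k<r$ this is an isomorphism by the first paragraph. For $k=r$ it is $s_P(A,B)$. The object $Q_{r-1}$ is an extension of shifts of the $Y^k$ with $k<r$. Hence the left vertical map in the commutative square
\[
\begin{array}{ccc}
R\Hom(\eis_I^-A_1,\,T_{Q_{r-1}}B)&\longrightarrow&R\Hom(\eis_I^-A_1,\,T_{Y^r}B)\\[2pt]
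\big\downarrow&&\big\downarrow\\[2pt]
R\Hom(A_1,\,\ct_IT_{Q_{r-1}}B)&\longrightarrow&R\Hom(A_1,\,\ct_IT_{Y^r}B)
\end{array}
\]
is an isomorphism. So is the bottom map, because $\ct_IT_{Q_r}=0$ by Proposition \ref{prop:vanishing}. The right vertical map therefore has a section, and so $s_P(A,B)$ has a section for every $B$.

Taking $B=\bD\,\eis_P\bD A$, we see that $\theta_P(A)$ has a left inverse. The same argument applies to $P^-$ and $\bD A$, so $\theta_{P^-}(\bD A)=\bD\theta_P(A)$ has a left inverse as well. Then $\theta_P(A)$ also has a right inverse, and it is an isomorphism.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Tensoring with $\Delta_P$ is an equivalence, so Theorem \ref{thm:compact} gives the assertions on compact objects in (1) and (2).

For the assertions on ULA objects we use the criterion in \ref{B1}. If $B$ is ULA on $\Bun_G$ and $A$ is compact on $\Bun_M$, then
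\[ R\Hom(A,\CT_{P*}B)=R\Hom(\Eis_{P!}A,B) \]
is perfect. So $\CT_{P*}B$ is ULA. Next let $A$ be ULA and supported on a finite union $Z$ of components of $\Bun_M$, and let $B$ be compact on $\Bun_G$. Then
\begin{align*}
R\Hom(B,\Eis_{P*}A)&=R\Hom\big((\CT_{P!}B)|_Z,\,A\big),\\
R\Hom(B,\Eis_{P!}A)&=\langle\CT_{P!}\bD B,A\rangle=R\Hom\big(\bD((\CT_{P!}\bD B)|_Z),\,A\big).
\end{align*}
In both lines the first argument on the right is compact, so both complexes are perfect. This completes (1) and (2).

Since $\Delta_{P^-}=\Delta_P^{-1}$, Theorem \ref{thm:second} shows that $\CT_{P!}$ is right adjoint to $\Eis_{P^-!}$. So is $\CT_{P^-*}$, which gives (3).

For compact $A$ and any $B$, we now have
\[ R\Hom(\bD\,\Eis_{P!}A,B)=\langle A,\CT_{P!}B\rangle=R\Hom(\bD A,\CT_{P!}B)=R\Hom(\Eis_{P^-!}\bD A,B). \]
This gives the first isomorphism in (4). Finally, Verdier duality turns $\p_!,\q_!,\p^*,\q^*$ into $\p_*,\q_*,\p^!,\q^!$. Together with \ref{B5}, this gives
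\begin{align*}
\DV\Eis_{P!}A&=\p_*(\q^!\DV A\otimes\IC_{\Bun_P}^{-1})=\Eis_{P*}\DV A,\\
\DV\CT_{P!}B&=\q_*(\p^!\DV B\otimes\IC_{\Bun_P}^{-1})=\CT_{P*}\DV B.\qedhere
\end{align*}
\end{proof}

\end{document}
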